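# Algebraic models for the odd-primary Adams spectral sequence through the $E_{2p-3}$-page

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baues and Jibladze computed the $E_3$-page of the Adams spectral sequence algebraically. For $n\le p-2$ we compute the $n$-th order Steenrod algebra as an explicit differential graded algebra, which extends their theorem to the pages $E_{n+1}$. For the sphere we show that $d_2,\dots,d_{p-2}$ equal the algebraic Novikov differentials in all stems and filtrations. We give a closed formula for $d_{p-1}$, and we determine all differentials through $d_{2p-4}$ from one algebraic cohomology class.

## 1. Introduction

### Previous results

Baues and Jibladze [BJ] proved that $E_3(Y,X)=\mathrm{Ext}_{\mathscr B}(\mathscr HX,\mathscr HY)$, where $\mathscr B$ is the secondary Steenrod algebra computed in [B1]. The best related results known to me are the following.

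* Nassau [N] found a small model of $\mathscr B$ at $p=2$, and used $BP$ to define a variant at odd primes. Baues [B2] conjectured differential graded models for the later pages.
* Baues–Blanc [BB] and Chua [C] described every page by higher order cohomology operations. In Chua's version, $E_{n+1}$ is computed in modules over a truncated ring spectrum, the $n$-th order Steenrod algebra. That algebra had been computed only for $n\le2$.
* By Novikov, Miller [M] and Andrews–Miller [AM], the Adams $d_2$ agrees with the algebraic Novikov $d_2$ up to terms of higher Cartan–Eilenberg filtration.
* Using Gheorghe–Wang–Xu [GWX], Wang and Zhang [WZ] matched the two $d_r$ at odd primes on classes from $\mathrm{Ext}^s_P(I^k/I^{k+1})$ with $s<2p-2$ and $r+k\le2p-2$. This is a bounded range of Adams filtrations, in which the error terms vanish for degree reasons.

### Notation

Let $p$ be odd, $q=2p-2$ and $m=p-2$. Everything is $p$-local, and $\mathbb Z$ means $\mathbb Z_{(p)}$. Spectra of finite type are assumed bounded below. Put $H=H\mathbb F_p$ and
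$$I=(p,v_1,v_2,\dots)\subset BP_*,\qquad P=BP_*BP/I=\mathbb F_p[t_1,t_2,\dots].$$
The $P$-comodule $V=I/I^2$ has basis $a_0,a_1,\dots$ and coaction
$$a_j\mapsto\sum_i a_i\otimes t_{j-i}^{p^i}.\tag{1}$$
We write $\mathrm{Ext}_P(N)$ for $\mathrm{Ext}_P(\mathbb F_p,N)$. The algebraic Novikov spectral sequence starts with $E_2=\mathrm{Ext}_P^{s,u}(\mathrm{Sym}^kV)$. Its differential $d_r^{\rm alg}$ raises $(s,u,k)$ by $(1,0,r-1)$.

For a $BP_*$-module $N$, define the truncated Rees module by
$$\mathcal R_n(N)_{u,k}=(I^kN/I^{k+n}N)_u,\qquad I^k=BP_*\text{ for }k\le0 .$$
It is a module over $\Lambda_n=\mathbb Z[\tau]/\tau^n$, where $\tau$ has bidegree $(0,-1)$. Put
$$R_n^\bullet(X)=\mathcal R_n\bigl(\pi_*(BP^{\wedge\bullet+1}\wedge X)\bigr),\qquad R_n^\bullet=R_n^\bullet(S).$$
The cosimplicial ring $R_n^\bullet$ is the cobar construction of the Hopf algebroid
$$R=\mathbb Z[\tau,a_0,a_1,\dots]/(\tau^n,\ \tau a_0-p),\qquad \Psi=R[t_1,t_2,\dots].$$
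Its structure maps come from those of $BP_*BP$ by setting $a_i=v_i/\tau$, with $v_0=p$. Compare [BJM].

We call $t=u+k$ the *weight*. A bigraded chain complex $N$ with $u$ even gives a weight-graded complex
$$(\mathrm{sh}\,N)^t=\bigoplus_{u+k=t}\Sigma^uN_{u,k}.$$
The functor $\mathrm{sh}$ is symmetric monoidal and preserves colimits. Put $C_n(X)=\mathrm{Tot}\,\mathrm{sh}\,R_n^\bullet(X)$ and $C_n=C_n(S)$. These are regraded cobar complexes, and
$$H_*C_n=\bigoplus_{s,u,k}\mathrm{Ext}^{s,u}_{BP_*BP}(BP_*,I^k/I^{k+n}).$$

The topological counterpart of $C_n(X)$ is $X_{[n]}$, the $\mathbb F_p$-synthetic analogue of $X$ modulo $\tau^n$, recalled in §2. It records the Adams spectral sequence of $X$ through $E_{n+1}$.

Call a finite type spectrum $X$ *$n$-sparse* if $H_*(X;\mathbb Z)$ is free and even, and any two distinct degrees in which $BP_*X\neq0$ differ by at least $n$. The sphere is $q$-sparse.

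### New results

**Theorem A.** *Let $1\le n\le p-2$. There is an equivalence $S_{[n]}\simeq C_n$ of graded $E_\infty$-$\Lambda_n$-algebras. For $n$-sparse $X$ there is a compatible equivalence of modules $X_{[n]}\simeq C_n(X)$.*

*In particular, the Adams and algebraic Novikov spectral sequences of the sphere are multiplicatively isomorphic through $E_{p-1}$, in all degrees. Tridegree $(s,u,k)$ corresponds to Adams bidegree $(s+k,u+k)$.*

Next let $K=R\otimes E[\mu_0,\mu_1,\dots]$ be the Koszul complex with $d\mu_i=a_i$. Grading by $\mathrm{sh}$, define the differential graded algebra
$$B_n=\mathrm{End}_{\Psi\text{-comod}}(\Psi\otimes_RK)\cong\mathrm{Hom}_R(\Psi\otimes_RK,K).$$

**Theorem B.** *Let $1\le n\le p-2$. The $n$-th order Steenrod algebra is equivalent to $B_n$, so the $n$-th order cohomology $\mathscr H_nX$ of a spectrum is a differential graded $B_n$-module. For all $X$ of finite type and all finite $Y$,*
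$$E_{n+1}(Y,X)\cong\tau^{n-1}\cdot\mathrm{Ext}_{B_n}(\mathscr H_nX,\mathscr H_nY).$$
*If $X$ is $n$-sparse, then $\mathscr H_nX\simeq\mathrm{Hom}_R(\mathcal R_n(BP_*X),K)$. In particular $\mathscr H_nS\simeq K$.*

Here Ext means graded morphisms in the derived category.

Beyond this range a correction term appears. It is built from two extensions of comodules. By (1), $V/\mathbb F_pa_0$ is the Frobenius twist $V^{(1)}$ with degrees raised by $q$. So $0\to\mathbb F_pa_0\to V\to V/\mathbb F_pa_0\to0$ defines a class $\theta\in\mathrm{Ext}^1_P(V^{(1)},\mathbb F_p)$. The Koszul and de Rham complexes give a class $e\in\mathrm{Ext}_P^{q}(\mathrm{Sym}^pV,V^{(1)})$, written out in (5). Let $\Theta$ be the composite in the derived category
$$\mathrm{Sym}^kV\xrightarrow{\ \Delta\ }\mathrm{Sym}^{k-p}V\otimes\mathrm{Sym}^pV\xrightarrow{1\otimes\theta e}\Sigma^{2p-1}\mathrm{Sym}^{k-p}V,$$
where $\Delta$ is a component of the comultiplication.

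Let $L$ be the $E_\infty$ cotangent complex of $R_m^\bullet$ over $\Lambda_m$. Define $\mathcal D_j$ to be the part of
$$\mathrm{Ext}^{jq+1}_{R_m^\bullet}(L,R_m^\bullet)$$
that raises $(u,k)$ by $(jq,m-jq)$. This group of derivations depends only on the explicit diagram of ordinary rings $R_m^\bullet$. Its elements act on $H_*C_m$. Let $\partial$ be the Bockstein on $H_*C_m$ associated with $0\to R_m^\bullet\to R_{2m}^\bullet\to R_m^\bullet\to0$.

**Theorem C.** *Let $p$ be any odd prime.*

1. *$\mathcal D_1\cong\mathbb F_p$, and a generator reduces modulo $\tau$ to a unit multiple of $\Theta$.*
2. *There is a generator $\delta\in\mathcal D_1$ with the following property. Let $1\le i\le p-2$, and let $x,y\in H_*C_1$ be classes on the Adams $E_2$-page of the sphere. Then $x$ survives to $E_{m+i}$ and $d_{m+i}x=[y]$ if and only if $x$ has a lift $\tilde x\in H_*C_m$ such that*
$$(\partial+\delta)\tilde x=\tau^{i-1}y\quad\text{after reduction to }H_*C_i.$$
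*This determines the spectral sequence through $E_{2p-3}$.*
3. *In particular, $d_{p-1}=d_{p-1}^{\rm alg}+c\,\Theta$ for a constant $c\in\mathbb F_p^\times$.*
4. *For $n\ge p-1$, the graded $E_\infty$-rings $S_{[n]}$ and $C_n$ are not equivalent.*

The choice of generator does not affect the pages up to isomorphism. Indeed, for a unit $\lambda$, multiplication by $\lambda^{u/q}$ is an automorphism of $R_n^\bullet$ that commutes with $\partial$ and rescales $\delta$ by $\lambda$.

**Scope.** The theorems go beyond $E_3$ for every $p\ge5$. For example, they reach $E_7$ at $p=5$ and $E_{11}$ at $p=7$. At $p=3$ they give a closed formula for $d_2$, and they say nothing new at $p=2$. The class $\delta$ is specified by uniqueness, with a closed formula only modulo $\tau$. Part 4 shows that the range of the $E_\infty$ equivalence in Theorem A is sharp. I do not claim that $\Theta$ is nonzero on any particular class.

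That sparseness can force algebraicity is an idea of Bousfield and Franke; see [P2]. Here it is combined with a connectivity estimate showing that, in the relevant range, polynomial rings behave like free $E_\infty$-rings.

## 2. The Adams filtration modulo $\tau^n$

We work in $\infty$-categories. A filtered spectrum is a graded $S[\tau]$-module, with $\tau$ of weight $-1$. Write $Z_{\ge t}$ for the $t$-connective cover of $Z$, and set
$$\Gamma^tX=\mathrm{Tot}\,(H^{\wedge\bullet+1}\wedge X)_{\ge t},\qquad X_{[n]}=\Gamma X\otimes_{S[\tau]}S[\tau]/\tau^n.$$
Thus $X_{[n]}^t=\Gamma^tX/\Gamma^{t+n}X$. We use the following standard facts; see [GIKR], [P1], [BHS, App. C] and [BJM].

**(F1)** The functor $\Gamma$ is lax symmetric monoidal, $\Gamma X$ is complete, and its spectral sequence is the Adams spectral sequence. Explicitly, $\pi_{t-s}X^t_{[1]}=E_2^{s,t}$. A class $x$ survives to $E_r$ with $d_rx=[y]$ exactly when it has a lift to $X_{[r-1]}$ that the connecting map $X_{[r-1]}\to\Sigma X_{[1]}$ sends to $y$. This fixes our sign convention. Factoring $\tau^{n-1}$ as $X_{[n]}\to X_{[1]}\to X_{[n]}$ gives
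$$E_{n+1}\cong\tau^{n-1}\pi_*X_{[n]}.\tag{2}$$

**(F2)** If $X$ is an $H$-module, then $\Gamma^tX=X_{\ge t}$. The functor $\Gamma$ preserves cofibre sequences that are short exact on $H_*$.

**(F3)** Let $X$ be a finite type wedge of even suspensions of $BP$. Its Adams spectral sequence collapses, and its Adams filtration is the $I$-adic filtration. Hence $\pi_uX_{[n]}^{u+k}=\mathcal R_n(\pi_*X)_{u,k}$, compatibly with all maps and products.

For $t<q$ the group $E_2^{s,t}(S)$ vanishes unless $s=t$. So the weight zero part of $S_{[q]}$ is a discrete ring, as in [C], and $S_{[q]}$ is an $E_\infty$-$\mathbb Z$-algebra. Consequently, for $n\le q$, the functors $X\mapsto X_{[n]}$ are lax symmetric monoidal functors to $\Lambda_n$-modules, compatible with base change in $n$.

**Lemma 2.1.** *If $E$ is an $E_\infty$-ring with $H_*E\ne0$, then $X_{[n]}\simeq\mathrm{Tot}\,(E^{\wedge\bullet+1}\wedge X)_{[n]}$.*

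*Proof.* By induction we may take $n=1$. Then $X^t_{[1]}=\Sigma^t\,\mathrm{Tot}\,\pi_t(H^{\wedge\bullet+1}\wedge X)$. For fixed $i$,
$$\pi_*(H^{\wedge i+1}\wedge E^{\wedge\bullet+1}\wedge X)=\pi_*(H^{\wedge i+1}\wedge X)\otimes(H_*E)^{\otimes\bullet+1}.$$
This is a resolution of $\pi_*(H^{\wedge i+1}\wedge X)$, because $\mathbb F_p\to H_*E$ splits linearly. Now interchange the two totalizations. ∎

## 3. Rigidity

Let $O$ be a commutative $\mathbb Z$-algebra and $N$ a free $O$-module. For a functor $F$ with $F(0)=0$, let
$$DF(N)=\mathrm{colim}_j\,\Sigma^{-j}\,\mathbf LF(\Sigma^jN)$$
be its stable derived functor [DP]. The operation $D$ is exact in $F$. It kills a tensor product of two such functors with flat values, because the $j$-th term of the colimit is then $j$-connective.

**Lemma 3.1.** *Let $W=O\otimes_{\mathrm{Sym}N}L_{\mathrm{Sym}N/O}$ be the derived $E_\infty$ indecomposables of the ordinary symmetric algebra. Its part of polynomial degree $l\ge1$ is naturally $W_l=D\mathrm{Sym}^l(N)$. This is $(2l-2)$-connective, and it vanishes for $1<l<p$.*

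*Proof.* Derived indecomposables are computed by stabilization [BM]: they are the colimit of $\Sigma^{-j}$ of the augmentation ideal of the $j$-fold suspension in augmented algebras. Homotopy pushouts of simplicial commutative rings and of $E_\infty$-rings are both derived tensor products. So that suspension is $\mathbf L\mathrm{Sym}(\Sigma^jN)$, which proves the first claim.

For $j\ge2$, décalage [SAG, §25.2.4] identifies $\mathbf L\mathrm{Sym}^l(\Sigma^jN)$ with $\Sigma^{2l}$ of the $l$-th derived divided power of $\Sigma^{j-2}N$. It is therefore $(2l+j-2)$-connective. For $1<l<p$, the functor $\mathrm{Sym}^l$ is a retract of the $l$-th tensor power, so $D$ kills it. ∎

Call a graded $E_\infty$-$\mathbb Z$-algebra $E$ *$n$-admissible* if $\pi_uE^{u+k}=0$ unless $q\mid u$ and $k>-n$.

**Lemma 3.2.** *Let $n\le p-2$ and let $E$ be $n$-admissible. Let $x$ have bidegree $(u,k)$, with $q\mid u$ and $k\le1$, and put $t=u+k$. Then evaluation at $x$ is an equivalence from the space of $E_\infty$-$\mathbb Z$-algebra maps $\mathrm{sh}\,\mathbb Z[x]\to E$ to the set $\pi_uE^t$.*

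*Proof.* First grade $\mathbb Z[x]$ by polynomial degree. We write it as the colimit of augmented $E_\infty$-algebras $F_1\to F_2\to\cdots$, with $F_l\to\mathbb Z[x]$ an equivalence in polynomial degrees $\le l$.

Let $F_1$ be free on $x$. Given $F_{l-1}$, let $N_l$ be the degree $l$ part of the fibre of $F_{l-1}\to\mathbb Z[x]$, and put
$$F_l=F_{l-1}\otimes_{\mathrm{Free}(N_l)}\mathbb Z .$$
Derived indecomposables preserve colimits, so $\Sigma N_l\simeq W_l$. By Lemma 3.1, $N_l=0$ for $l<p$, and $N_l$ is always $(2l-3)$-connective.

Now give $x$ bidegree $(u,k)$ and apply $\mathrm{sh}$. The $l$-th attaching object becomes $\Sigma^{lu}N_l$, in weight $lt$. Suppose that $l\ge p$, $d\ge2l-3$ and $\pi_{lu+d}E^{lt}\ne0$. Then $d$ is even, so $d\ge2l-2$. The $k$-degree of this group is
$$lk-d\le l-(2l-2)\le2-p\le-n,$$
which contradicts admissibility. Hence $\mathrm{Map}(\Sigma^{lu}N_l,E^{lt})$ is contractible for every $l\ge2$. It follows that
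$$\mathrm{Map}(\mathrm{sh}\,\mathbb Z[x],E)\simeq\mathrm{Map}(\mathrm{sh}\,F_1,E)=\Omega^{\infty+u}E^t.$$
If $i>0$ and $\pi_{u+i}E^t\neq0$, then $i\ge q$. This gives $k-i\le1-q\le-n$, again a contradiction. So the space is discrete. ∎

**Proposition 3.3.** *Let $n\le p-2$, and let $E$ and $E'$ be $n$-admissible. Suppose $\pi_*E=\mathbb Z[x_1,x_2,\dots]/(r_1,\dots,r_c)$, where the $r_i$ form a regular sequence, and all generators and relations are homogeneous with $q\mid u$ and $k\le1$. Then*
$$\mathrm{Map}_{E_\infty\text{-}\mathbb Z}(E,E')\simeq\mathrm{Hom}_{\text{bigraded rings}}(\pi_*E,\pi_*E').$$

*Proof.* A polynomial ring is the $E_\infty$ coproduct of polynomial rings in one variable. So Lemma 3.2 gives a map $\mathrm{sh}\,\mathbb Z[x_*]\to E$ realizing the generators. By the same lemma, its restriction along $y_i\mapsto r_i$ is homotopic to the map $y_i\mapsto0$. We obtain a map
$$\mathrm{sh}\bigl(\mathbb Z[x_*]\otimes^{\mathbf L}_{\mathbb Z[y_1,\dots,y_c]}\mathbb Z\bigr)\to E,$$
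which is an equivalence by regularity. Map this pushout into $E'$. By Lemma 3.2 the result is a fibre product of sets, namely the set of solutions of $r_1=\dots=r_c=0$ in $\pi_*E'$. ∎

## 4. Proof of Theorem A

Since $BP$ is not an $E_\infty$-ring [Se], we need a substitute.

**Lemma 4.1.** *There are an $E_\infty$-ring $M$ and homotopy ring maps $f:BP\to M$ and $g:M\to BP$ with $gf=1$, such that $\pi_*M=BP_*[y_1,y_2,\dots]$. The degrees of the $y_j$ are positive multiples of $q$, and $M$ is a finite type wedge of suspensions of $BP$.*

*Proof.* Let $\ell$ be the Adams summand. Then $\Sigma^q\ell$ is a summand of the $p$-local spectrum $bu=\Sigma^2ku$. Let $M$ be the Thom spectrum of $\Sigma^q\ell\to bu\to bgl_1S$. It is an $E_\infty$-ring mapping to $MU$.

By the Thom isomorphism, $H_*M$ is a retract of the connected graded polynomial algebra $H_*BU$, so it is polynomial. The integral homology is torsion-free, so a rational count shows that there is one generator in each degree $q,2q,\dots$. In these degrees $H_*M\to H_*MU$ is an isomorphism on indecomposables. Hence the ring map $g:M\to MU\to BP$ is onto in homology.

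The Milnor–Moore theorem [R, A1.1.17] now gives $H_*M\cong P\otimes G$ as comodules, where $G$ is the algebra of primitives. The Adams $E_2$-page of $M$ is therefore even, and the spectral sequence collapses. So $M$ is complex orientable and receives a ring map $f$ from $BP$. The composite $gf$ is the identity on homology, so after adjusting $g$ we have $gf=1$.

Multiplication $H_*BP\otimes G\to H_*M$ is injective on primitives, hence injective, hence bijective by counting dimensions. Thus $G$ is a retract of $H_*M$ and is polynomial. Lift its generators to $y_j\in\pi_*M$. The monomials in the $y_j$ define a map from a wedge of suspensions of $BP$ to $M$. It is a homology isomorphism, so it is an equivalence. ∎

Define $\tilde R_n^\bullet(X)$ like $R_n^\bullet(X)$, with $M$ in place of $BP$. Two ring maps $\alpha,\beta$ induce cosimplicially homotopic maps of cobar constructions, through the maps $\alpha^{\wedge j}\wedge\beta^{\wedge(i+1-j)}$. All these maps preserve Adams filtration. Therefore
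$$f\text{ and }g\text{ induce inverse cosimplicial homotopy equivalences between }R_n^\bullet(X)\text{ and }\tilde R_n^\bullet(X).\tag{3}$$

Put $T_n^\bullet=(M^{\wedge\bullet+1})_{[n]}$. By (F3), $\pi_*T_n^\bullet=\tilde R_n^\bullet$. Each $\tilde R_n^i$ has the form
$$\mathbb Z[\tau,a_0,a_1,\dots,z_1,z_2,\dots]/(\tau^n,\ \tau a_0-p),$$
where the $a_j$ have $k=1$, the $z_j$ have $k=0$, and all $u$-degrees are multiples of $q$.

Let $n\le p-2$. Proposition 3.3 applies to $\Lambda_n$, to every $T_n^i$, and to every $\mathrm{sh}\,\tilde R_n^i$. On the full subcategory spanned by these objects, $\pi_*$ is thus a fully faithful functor to an ordinary category. So the identification of homotopy rings lifts to an equivalence of cosimplicial $E_\infty$-$\Lambda_n$-algebras
$$T_n^\bullet\simeq\mathrm{sh}\,\tilde R_n^\bullet.\tag{4}$$
Totalizing and using Lemma 2.1 and (3) gives $S_{[n]}\simeq C_n$.

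Now let $X$ be $n$-sparse. The modules $(M^{\wedge i+1}\wedge X)_{[n]}$ and $\mathrm{sh}\,\tilde R^i_n(X)$ are free on generators of bidegrees $(u,0)$ with $H_uX\ne0$. Fix a map between two of our rings. The space of compatible maps from one of these modules to another, $N'$, is a product of spaces $\Omega^{\infty+u}(N')^u$.

For $j\ge n$, the group $\pi_{u+j}(N')^u$ vanishes because its $k$-degree is $-j$. For $0<j<n$ it vanishes by sparseness. So $\pi_*$ is also fully faithful on these pairs of a ring and a module. The same argument then gives $X_{[n]}\simeq C_n(X)$.

These equivalences are $\Lambda_n$-linear, so they respect reduction modulo powers of $\tau$ and the associated connecting maps. On the algebraic side those maps define the algebraic Novikov spectral sequence. Theorem A follows from (F1). ∎

## 5. Proof of Theorem B

Put $\mathscr H_nX=F(X,H)_{[n]}$ and $\mathcal A_n=\mathscr H_nH$. By (F2), the weight $t$ part of $\mathscr H_nX$ is the Postnikov section of $F(X,H)$ in degrees $[t,t+n)$. Up to regrading, these are Chua's $n$-th order cohomology and $n$-th order Steenrod algebra.

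**Step 1.** *Composition gives an equivalence $F(Y,X)_{[n]}\to\mathrm{RHom}_{\mathcal A_n}(\mathscr H_nX,\mathscr H_nY)$.*

This step is due to Chua [C]; here is a short proof. If $X$ is a finite type wedge of suspensions of $H$, then $\mathscr H_nX$ is free and the claim is immediate. In general put $X^\bullet=H^{\wedge\bullet+1}\wedge X$. By Lemma 2.1, $F(Y,X)_{[n]}\simeq\mathrm{Tot}\,F(Y,X^\bullet)_{[n]}$. Also $|\mathscr H_nX^\bullet|\to\mathscr H_nX$ is an equivalence, since modulo $\tau$ it is the bar resolution of $H^*X$. The claim follows.

By (2), it remains to identify $\mathcal A_n$ and the modules.

**Step 2.** *For $X$ of finite type, evaluation gives an equivalence $\mathscr H_nX\to\mathrm{RHom}_{S_{[n]}}(X_{[n]},H_{[n]})$.*

This is clear for spheres. Choose a minimal cell structure on $X$. Its skeletal cofibre sequences are short exact on $H_*$, so by (F2) the claim holds for each skeleton $X^{(d)}$. In each weight, $(X^{(d)})_{[n]}$ and $\mathscr H_nX^{(d)}$ agree with $X_{[n]}$ and $\mathscr H_nX$ for large $d$. Passing to the limit proves the claim.

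Taking $X=H$ gives an equivalence of algebras $\mathcal A_n\simeq\mathrm{REnd}_{S_{[n]}}(H_{[n]})$.

**Step 3.** For a differential graded $\Psi$-comodule $N$, let $C(N)$ be its cobar complex, a module over $C(R)=C_n$. Put $\mathcal K=\Psi\otimes_RK$. *Under Theorem A, the module $H_{[n]}$ corresponds to $C(\mathcal K)$.*

The comodule $\mathcal K$ is extended, so $C(\mathcal K)\simeq K$. The sequence $a_0,a_1,\dots$ is regular in $R$, so $K$ has homology $\mathbb F_p[\tau]/\tau^n$, in homological degree zero. The homotopy of $H_{[n]}$ is the same.

The ring $C_n$ is connective, with $\pi_0C_n=\Lambda_n[a_0]/(\tau a_0-p)$. Both modules are therefore ordinary modules over $\pi_0C_n$. Both are generated in weight $0$ and vanish in weight $1$, so both are $\pi_0C_n/(a_0)$.

**Step 4.** *For $N=\mathcal K$, and for $N=\mathcal R_n(BP_*X)$ with $X$ $n$-sparse, the map*
$$\mathrm{Hom}_R(N,K)=\mathrm{Hom}_\Psi(N,\mathcal K)\to\mathrm{RHom}_{C_n}(C(N),C(\mathcal K))$$
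*is an equivalence.*

For $N=R$ this map is the equivalence $K\to C(\mathcal K)$. Each of the two given comodules is $R$-free, with finitely many basis elements below any given weight. For $\mathcal K$, take the monomials in the $t_i$ and $\mu_i$ as basis.

Filter $N$ by the weight of the basis elements. The reduced coaction lowers this filtration. So does the differential, because the coefficients in $R$ of $\eta_R(a_i)$ have positive weight. The filtration quotients are thus finite sums of shifts of $R$, and the claim holds at each stage. Both sides carry the union to the homotopy limit, which proves the claim.

For $N=\mathcal K$ the map is multiplicative, so Steps 2 and 3 give $B_n\simeq\mathcal A_n$. For $N=\mathcal R_n(BP_*X)$, Step 2 and Theorem A give the stated model of $\mathscr H_nX$. ∎

## 6. The groups $\mathcal D_j$

Write $Q=\mathrm{Sym}\,V=\mathbb F_p[a_0,a_1,\dots]$. The following lemma is classical, and we include its proof.

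**Lemma 6.1.** *We have $\mathrm{Ext}_P^0(Q)=\mathbb F_p[a_0]$. If $b>0$ is prime to $p$, then $\mathrm{Ext}_P^{1,bq}(\mathrm{Sym}^iV)$ is $\mathbb F_p$ for $i=b-1$ and zero otherwise.*

*Proof.* By (1), the assignments $a_j/a_0\mapsto t_j$ and $a_{j+1}/a_1\mapsto t_j^p$ give comodule isomorphisms
$$a_0^{-1}Q\cong\mathbb F_p[a_0^{\pm1}]\otimes P,\qquad a_1^{-1}(Q/a_0)\cong\mathbb F_p[a_1^{\pm1}]\otimes\mathbb F_p[t_1^p,t_2^p,\dots].$$
So the primitives of $Q$ are $\mathbb F_p[a_0]$, the primitives of $Q/a_0$ are $\mathbb F_p[a_1]$, and $\mathrm{Ext}^1_P(Q)$ is $a_0$-power torsion.

The kernel of $a_0$ on $\mathrm{Ext}_P^{1,bq}(Q)$ is spanned by the Bockstein of $a_1^b$, which has polynomial degree $b-1$. Its reduction modulo $a_0$ is $b\,a_1^{b-1}[t_1]$. This is not a coboundary, because $Q/a_0$ has no nonzero element of polynomial degree $b-1$ and internal degree $bq$. So the Bockstein is nonzero and is not divisible by $a_0$. Since the group is $a_0$-power torsion, this class spans it. ∎

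We now define $e$, using the Koszul and de Rham complexes as in [FLS] and [FS]. A related extension obstructs formality in Petrov's work [Pe].

For a free module $N$ over an $\mathbb F_p$-algebra, put $\Omega^i=\mathrm{Sym}^{p-i}N\otimes\bigwedge^iN$. Let $\kappa:\Omega^i\to\Omega^{i-1}$ be the Koszul differential and $d$ the de Rham differential. Put $Z^i=\ker(\kappa|\Omega^i)$. Since $d\kappa+\kappa d=p=0$, the map $d$ preserves $Z^*$.

**Lemma 6.2.** *The natural sequence*
$$0\to N^{(1)}\to Z^0\xrightarrow{d}\cdots\xrightarrow{d}Z^{p-2}\xrightarrow{d}\Omega^{p-1}\xrightarrow{\kappa}\cdots\xrightarrow{\kappa}\Omega^1\xrightarrow{\kappa}\mathrm{Sym}^pN\to0\tag{5}$$
*is exact. Its class $e:\mathrm{Sym}^pN\to\Sigma^qN^{(1)}$ factors through a natural map $W_p\to\Sigma^qN^{(1)}$ that is an isomorphism on $\pi_q$.*

*Proof.* The Koszul complex is exact, so there is a short exact sequence of complexes $0\to Z^*\to\Omega^*\to Z^{*-1}\to0$, up to sign. By Cartier's theorem, the cohomology of $(\Omega^*,d)$ is $N^{(1)}$ in degrees $0$ and $1$, spanned by the $x^p$ and the $x^{p-1}dx$, and is zero otherwise.

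Since $\kappa(x^{p-1}dx)=x^p$, the map $H^1\Omega\to H^0Z$ is an isomorphism. The long exact sequence then gives $H^0Z=N^{(1)}$ and $H^iZ=0$ for $i>0$. Splicing with the Koszul complex along $Z^{p-1}$ gives (5).

Apply $D$. It fixes the additive functor $N^{(1)}$, which gives the factorization. It kills $\Omega^i$ for $0<i<p$. Hence $DZ^i=\Sigma^{-i}W_p$, which is $(q-i)$-connective.

The fibre of $e$ is the complex of middle terms of (5), with $Z^i$ in homological degree $q-1-i$. After applying $D$, its connectivity is at least
$$\min_{i\le p-2}(2q-1-2i)=q+1.$$
So the map is an isomorphism on $\pi_q$. ∎

**Proposition 6.3.** *We have $\mathcal D_j=0$ for $j\ne0,1$. Reduction modulo $\tau$ embeds $\mathcal D_1$ in a group of order $p$, generated by a derivation whose underlying map is $\Theta$.*

*Proof.* For $j<0$ the Ext degree is negative. Since $L$ is connective, the group vanishes.

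Let $j\ge1$. We have $R_1^\bullet=\mathrm{Sym}_{O^\bullet}V^\bullet$, where $O^\bullet=P^{\otimes\bullet}$ and $V^\bullet$ is the cartesian $O^\bullet$-module attached to the comodule $V$. We omit the bullets from now on.

Filter the target $R_m$ by powers of $\tau$, and use base change for $L$. The quotient indexed by $i$, where $0\le i<m$, contributes the part $G_{j,i}$ of $\mathrm{Ext}^{jq+1}_{R_1}(L_{R_1/\mathbb Z},R_1)$ of bidegree $(jq,\epsilon)$. Here
$$\epsilon=m+i-jq\le-(j-1)q-3 .$$
It suffices to show that $G_{j,i}=0$ for $(j,i)\neq(1,0)$, and to compute $G_{1,0}$.

The complex $L_{O/\mathbb Z}$ lies in $k=0$, while $R_1$ lies in $k\ge0$. Since $\epsilon<0$, we may replace $L_{R_1/\mathbb Z}$ by $L_{R_1/O}$. Now $R_1$ is a Hopf algebra over $O$, so the shearing isomorphism gives $L_{R_1/O}\simeq R_1\otimes_OW$. The universal derivation becomes
$$R_1\xrightarrow{\Delta}R_1\otimes_OR_1\to R_1\otimes_OW.\tag{6}$$
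Thus, in $u$-degree $jq$,
$$G_{j,i}=\prod_{l\ge-\epsilon}\mathrm{Ext}_O^{jq+1}(W_l,\mathrm{Sym}^{l+\epsilon}V).$$

If $j\ge2$, every $l$ in this product satisfies $2l-2\ge2(j-1)q+4>jq+1$. So $G_{j,i}=0$ by Lemma 3.1.

If $j=1$, then $\epsilon=i-p$ and $l\ge3$. By Lemma 3.1 only $l=p$ contributes. Lemma 6.2 gives an exact sequence, in $u$-degree $q$,
$$0\to\mathrm{Ext}^1_O(V^{(1)},\mathrm{Sym}^iV)\to G_{1,i}\to\mathrm{Hom}_O(\pi_{q+1}W_p,\mathrm{Sym}^iV).$$
These modules are cartesian, because $W_p$ commutes with base change from $\mathbb F_p$. Extensions of cartesian modules are cartesian. So the outer groups can be computed in $P$-comodules.

Any map from a nonnegatively graded comodule to $Q$ that raises degree by $q$ is zero. Otherwise the bottom of its image would contain a nonzero primitive of positive degree, contradicting Lemma 6.1. So the right-hand group vanishes.

Filter $V^{(1)}$ by its basis elements $a_h^{(1)}$. The preceding observation also shows that no $\lim^1$ term arises. Since $|a_h^{(1)}|+q=q(1+p+\dots+p^h)$, the element $a_h^{(1)}$ contributes
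$$\mathrm{Ext}_P^{1,\,q(1+p+\dots+p^h)}(\mathrm{Sym}^iV).$$
As $i<p$, Lemma 6.1 shows that this vanishes unless $h=i=0$, when it is $\mathbb F_p$.

Hence $G_{1,i}=0$ for $i>0$, and $G_{1,0}$ has dimension at most one. It contains $\theta$, which is nonzero because $a_1$ is not primitive. By (6) and Lemma 6.2, the corresponding derivation has underlying map $\Theta$. ∎

## 7. Proof of Theorem C

**Lemma 7.1.** *Let $n\ge p-1$. Let $U^\bullet$ be a bigraded cosimplicial ordinary commutative ring, with $u$ even and $k$ bounded below. Suppose its normalized cochains of degree $s$ lie in $u\ge qs$. Then $S_{[n]}$ is not equivalent to $\mathrm{Tot}\,\mathrm{sh}\,U^\bullet$ as a graded $E_\infty$-ring.*

*Proof.* In a graded $E_\infty$-ring $E$, a class $a\in\pi_0E^1$ has a total $p$-th power $\mathcal P(a):\Sigma^\infty_+B\mathbb Z/p\to E^p$.

Take first $E=\mathrm{Tot}\,\mathrm{sh}\,U^\bullet$. The $E_\infty$-map $\mathrm{Tot}\,U^\bullet_{u=0}\to E$ is onto on $\pi_0$, because $u=s$ and $u\ge qs$ force $u=0$. Its source has no positive homotopy. So every $\mathcal P(a)$ is zero on positive homotopy groups.

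Now let $a\in\pi_0\Gamma^1S$ lift $p$. Forgetting the filtration turns $\mathcal P(a)$ into $\mathcal P(p)$. This is represented by the $\mathbb Z/p$-set $\{1,\dots,p\}^p$, which has $p$ fixed points and $p^{p-1}-1$ free orbits. So on the reduced suspension spectrum, $\mathcal P(p)$ is a unit multiple of the transfer.

By the Kahn–Priddy theorem [KP], the transfer is onto on $p$-primary homotopy in positive degrees. Choose $z\in\pi_{q-1}\Sigma^\infty B\mathbb Z/p$ with $\mathcal P(p)z=\alpha_1$. Then $\mathcal P(a)z\in\pi_{q-1}\Gamma^pS$ is nonzero.

In stem $q-1$ the Adams $E_2$-page is spanned by $h_0$, which has weight $q$. Since $p+n>q$, we have $\pi_{q-1}\Gamma^{p+n}S=0$. So $\mathcal P(a)z$ remains nonzero in $S_{[n]}$. ∎

Taking $U^\bullet=R_n^\bullet$ proves part 4 of Theorem C. We prove the other parts together.

**Step 1: the two connecting maps differ by a derivation.** Since $2m\le q$, the object $T^\bullet_{2m}$ is a $\Lambda_{2m}$-algebra. The ideal $J=\tau^m\Lambda_{2m}$ has square zero and is free of rank one over $\Lambda_m$. By [HA, §7.4.1], $\Lambda_{2m}$ is the pullback of two sections $\Lambda_m\to\Lambda_m\oplus\Sigma J$. One is the zero derivation, and we call the other $\eta$.

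Tensor this square over $\Lambda_{2m}$ with any $\Lambda_{2m}$-algebra $E$, and put $\bar E=E\otimes_{\Lambda_{2m}}\Lambda_m$. Use the zero section to identify the last corner with $\bar E\oplus\Sigma J\otimes_{\Lambda_m}\bar E$. This exhibits $E$, naturally, as the square-zero extension of $\bar E$ by a derivation
$$\phi_E:\bar E\to\Sigma J\otimes_{\Lambda_m}\bar E .$$
Its underlying map is the connecting map, and its restriction to $\Lambda_m$ is induced by $\eta$.

Apply this to $T_{2m}^\bullet$ and to $\mathrm{sh}\,\tilde R_{2m}^\bullet$. By (4), their reductions are equivalent as cosimplicial $\Lambda_m$-algebras. The resulting derivations $\phi_{\rm top}$ and $\phi_{\rm alg}$ agree on $\Lambda_m$. Their difference therefore lifts to a $\Lambda_m$-linear derivation.

Precompose this difference with $f$ and postcompose it with $g$. Since $gf=1$, we obtain a $\Lambda_m$-linear derivation
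$$\gamma:\mathrm{sh}\,R_m^\bullet\to\Sigma\,\mathrm{sh}\,R_m^\bullet$$
raising weight by $m$. By naturality, $\phi=g\phi_{\rm alg}f$ classifies $\mathrm{sh}\,R_{2m}^\bullet$.

Let $E^\bullet$ be the square-zero extension classified by $\phi+\gamma=g\phi_{\rm top}f$. It is obtained from $T^\bullet_{2m}$ by pulling back along $f$ and pushing the ideal forward along $g$. By (3) and Lemma 2.1,
$$S_{[2m]}\simeq\mathrm{Tot}\,E^\bullet\tag{7}$$
as graded $E_\infty$-rings. Under Theorem A, the connecting map $S_{[m]}\to\Sigma S_{[m]}$ becomes $\mathrm{Tot}(\phi+\gamma)$.

**Step 2: the components of $\gamma$.** The cotangent complex of $\mathrm{sh}\,R_m^\bullet$ over $\Lambda_m$ is $\mathrm{sh}\,L$. The right adjoint of $\mathrm{sh}$ sends $N$ to $(\Sigma^{-u}N^{u+k})_{u,k}$. Each weight of $R_m^\bullet$ involves only finitely many $u$, all divisible by $q$. By adjunction, the group of derivations containing $\gamma$ is therefore $\prod_j\mathcal D_j$. Proposition 6.3 gives
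$$\gamma=\gamma_0+\delta,\qquad\gamma_0\in\mathcal D_0,\quad\delta\in\mathcal D_1 .$$

**Step 3: the underlying map of $\gamma_0$ is null.** Fix a weight and work in the derived category of cosimplicial abelian groups. For either extension in Step 1, the connecting map has the form
$$\bigoplus_u\Sigma^u\tilde R^\bullet_{m,u}\to\bigoplus_u\Sigma^{u+1}\tilde R^\bullet_{m,u},$$
where we suppress $k$ from the notation.

Both extensions are short exact on homotopy groups, so their Postnikov sections are again cofibre sequences. Hence the diagonal entry of the connecting map at $u$ is the class of the extension on $\pi_u$. By (F3), in both cases this extension is
$$0\to\tilde R^\bullet_{m,u}\to\tilde R^\bullet_{2m,u}\to\tilde R^\bullet_{m,u}\to0 .$$
So the diagonal entries of $\phi_{\rm top}-\phi_{\rm alg}$ vanish. As $f$ and $g$ preserve $u$, the same holds for $\gamma$. These entries form the underlying map of $\gamma_0$.

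It follows that the connecting map $S_{[m]}\to\Sigma S_{[m]}$ induces $\partial+\delta$ on $H_*C_m$.

**Step 4: $\delta\ne0$.** Suppose $\delta=0$. Then $\phi+\gamma$ is obtained by applying $\mathrm{sh}$ to a bigraded derivation. So $E^\bullet=\mathrm{sh}\,U^\bullet$, where $U^\bullet$ is a bigraded square-zero extension of $R_m^\bullet$ by $J\otimes_{\Lambda_m}R_m^\bullet$.

Such an extension is levelwise discrete and satisfies the hypotheses of Lemma 7.1. Since $2m\ge p-1$, this contradicts (7). Thus $\delta\neq0$, and Proposition 6.3 gives part 1.

**Step 5: the differentials.** Let $r=m+i$ with $1\le i\le m$. Suppressing weight shifts, there is a map of cofibre sequences
$$\begin{array}{ccccc}
S_{[r]}&\to&S_{[r-1]}&\to&\Sigma S_{[1]}\\
\|&&\downarrow&&\downarrow{\scriptstyle\tau^{i-1}}\\
S_{[r]}&\to&S_{[m]}&\to&\Sigma S_{[i]} .
\end{array}$$
Its right square is cartesian. By Step 3, the bottom connecting map induces the reduction of $\partial+\delta$ modulo $\tau^i$. So a pair $(\tilde x,y)$ comes from $\pi_*S_{[r-1]}$ exactly when $(\partial+\delta)\tilde x=\tau^{i-1}y$ in $H_*C_i$. By (F1) this proves part 2.

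For $i=1$, the reduction of $\partial\tilde x$ represents $d^{\rm alg}_{p-1}x$. By part 1, the reduction of $\delta\tilde x$ is $c\,\Theta x$ for a fixed unit $c$. This proves part 3. ∎

## References

* [AM] M. Andrews, H. Miller, *Inverting the Hopf map*, J. Topol. 10 (2017).
* [B1] H.-J. Baues, *The algebra of secondary cohomology operations*, Birkhäuser, 2006.
* [B2] H.-J. Baues, *A conjecture on homotopy groups of spheres, details on the algebra of higher cohomology operations*, arXiv:0807.0168.
* [BB] H.-J. Baues, D. Blanc, *Higher order derived functors and the Adams spectral sequence*, J. Pure Appl. Algebra 219 (2015).
* [BHS] R. Burklund, J. Hahn, A. Senger, *Galois reconstruction of Artin–Tate $\mathbb R$-motivic spectra*, arXiv preprint, 2020.
* [BJ] H.-J. Baues, M. Jibladze, *Computation of the $E_3$-term of the Adams spectral sequence*, arXiv:math/0407045.
* [BJM] J. F. Baer, M. Johnson, P. Marek, *Stable comodule deformations and the synthetic Adams–Novikov spectral sequence*, arXiv:2402.14274.
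* [BM] M. Basterra, M. Mandell, *Homology and cohomology of $E_\infty$ ring spectra*, Math. Z. 249 (2005).
* [C] D. Chua, *The $E_3$ page of the Adams spectral sequence*, arXiv:2105.07628.
* [DP] A. Dold, D. Puppe, *Homologie nicht-additiver Funktoren. Anwendungen*, Ann. Inst. Fourier 11 (1961).
* [FLS] V. Franjou, J. Lannes, L. Schwartz, *Autour de la cohomologie de Mac Lane des corps finis*, Invent. Math. 115 (1994).
* [FS] E. Friedlander, A. Suslin, *Cohomology of finite group schemes over a field*, Invent. Math. 127 (1997).
* [GIKR] B. Gheorghe, D. Isaksen, A. Krause, N. Ricka, *$\mathbb C$-motivic modular forms*, J. Eur. Math. Soc. 24 (2022).
* [GWX] B. Gheorghe, G. Wang, Z. Xu, *The special fiber of the motivic deformation of the stable homotopy category is algebraic*, Acta Math. 226 (2021).
* [HA] J. Lurie, *Higher Algebra*.
* [KP] D. Kahn, S. Priddy, *Applications of the transfer to stable homotopy theory*, Bull. Amer. Math. Soc. 78 (1972).
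* [M] H. Miller, *On relations between Adams spectral sequences, with an application to the stable homotopy of a Moore space*, J. Pure Appl. Algebra 20 (1981).
* [N] C. Nassau, *On the secondary Steenrod algebra*, arXiv:1011.2471.
* [P1] P. Pstrągowski, *Synthetic spectra and the cellular motivic category*, arXiv:1803.01804.
* [P2] P. Pstrągowski, *Chromatic homotopy theory is algebraic when $p>n^2+n+1$*, Adv. Math. 391 (2021).
* [Pe] A. Petrov, *Non-decomposability of the de Rham complex and non-semisimplicity of the Sen operator*, arXiv:2302.11389.
* [R] D. Ravenel, *Complex cobordism and stable homotopy groups of spheres*, 2nd ed., AMS Chelsea, 2004.
* [SAG] J. Lurie, *Spectral Algebraic Geometry*.
* [Se] A. Senger, *The Brown–Peterson spectrum is not $\mathbb E_{2(p^2+2)}$ at odd primes*, arXiv:1710.09822.
* [WZ] X. Wang, Y. Zhang, *A correspondence between higher Adams differentials and higher algebraic Novikov differentials at odd primes*, arXiv:2305.12630.
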